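# Mordell–Weil groups in non-abelian $p$-adic Lie towers of function fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a non-isotrivial elliptic curve over a complex function field has a finitely generated group of points over every nilpotent $p$-adic Lie extension with finitely many ramified places. This answers a question of Ellenberg for all solvable $p$-adic Lie towers in characteristic zero. For towers cut out by the cohomology of a smooth projective variety, such as the division fields of another abelian variety, we obtain a power saving for the growth of the rank. Both results extend to abelian varieties all of whose factors degenerate somewhere. They come from a lower bound for the monodromy of a de Rham local system on a small $p$-adic disc.

## 1. Introduction

A recurring question in arithmetic geometry is how the points of an abelian variety grow along an infinite tower of fields. Over number fields it led to the Iwasawa theory of Mazur and Harris [Ma, Ha]. Over function fields of positive characteristic it is the source of Ulmer's curves of large rank [Ul]. For function fields of characteristic zero it was raised by Silverman [Si] and by Ellenberg [El, question 1], who asked when the Mordell–Weil group of an elliptic curve over a tower of étale covers is finitely generated, with particular attention to $p$-adic Lie towers. Dolce and Tropeano [DT] have recently settled the case of abelian towers. In this paper we treat towers that are not abelian.

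### 1.a. Motivation and overview

Fix a prime $p$, and let $K$ be the function field of a complex curve. We call an abelian variety $A$ over $K$ *degenerating* if every non-zero abelian subvariety of $A_{\bar K}$ fails to have potentially good reduction at some place. An elliptic curve is degenerating if and only if it is not isotrivial. We have two kinds of towers in mind.

**Example 1.1.** Take $K=\mathbb C(t)$.

(a) The maximal pro-$p$ extension of nilpotency class at most $c$ that is unramified outside $\{0,1,\infty\}$ is a $p$-adic Lie extension. For $c=1$ it is the tower of Fermat curves, and for $c=2$ its group is the Heisenberg group.

(b) For a non-isotrivial elliptic curve $B$, the fields $K(B[p^n])$ form a tower with Lie algebra $\mathfrak{sl}_2$. No level of it has an infinite abelian extension inside the tower.

The results of [DT] cover the case $c=1$ of (a). They apply to arbitrary abelian varieties and to the full maximal abelian extension with given ramification. Earlier, Ellenberg and Pacheco [El, Pa] had obtained finite generation in certain $\mathbb Z_p$-towers under hypotheses on the Galois action. For the geometric rank in general non-abelian towers, the bounds known to us are linear in the degree [Pál, Kl]. We prove the following.

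**Theorem 1.2.** *Let $A$ be a degenerating abelian variety over $K$. Let $K_\infty/K$ be a Galois extension, unramified outside finitely many places, whose group is a $p$-adic Lie group with nilpotent Lie algebra. Then $A(K_\infty)$ is finitely generated.*

Ellenberg's towers are defined over the field of constants of the curve. When this field is finitely generated, solvable towers have nilpotent Lie algebra, so we get finite generation for all of them (corollary 2.4). Some hypothesis on the Galois group is needed: [DT, §6.3] gives a pro-$2$ tower with fixed branch locus in which the rank is unbounded.

For towers as in example 1.1(b) we prove that the Mordell–Weil group is cotorsion over the Iwasawa algebra. This gives:

**Theorem 1.3.** *Let $A$ be a degenerating abelian variety and $Y$ a smooth projective variety over $K$. Put $L=H^i(Y_{\bar K},\mathbb Z_p)/\mathrm{torsion}$, and let $K_n$ be the extension of $K$ cut out by $L/p^nL$. If the image of $\mathrm{Gal}(\bar K/K)$ in $\mathrm{GL}(L)$ has dimension $d>0$, then*
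$$\operatorname{rk}A(K_n)=O\bigl([K_n:K]^{1-1/d}\bigr).$$

For instance, the rank of a non-isotrivial elliptic curve in the tower of example 1.1(b) is $O(p^{2n})$, while the degree is of order $p^{3n}$. We do not know whether the rank is bounded in this tower, so Ellenberg's question remains open for non-solvable groups. Our method also says nothing about factors of $A$ with potentially good reduction everywhere.

### 1.b. The arithmetic framework

The proofs take place over a number field $k$, which we enlarge whenever convenient. Let $U$ be a smooth geometrically connected curve over $k$ with a rational point, and put
$$K=\bar k(U),\qquad \pi=\pi_1(U_{\bar k})\ \subset\ \Pi=\pi_1(U).$$
A *local system* is a continuous representation of $\Pi$ on a finite dimensional $\mathbb Q_p$-vector space. Its *constituents* are the simple subquotients of its restriction to $\pi$. A constituent is *of geometric origin* if it occurs in $R^if_*\mathbb Q_p$ for some smooth projective morphism $f$ to $U_{\bar k}$. The class of local systems with constituents of geometric origin is stable under subquotients, extensions, tensor products, duals and pullback to finite covers.

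If a local system $L$ is de Rham at an embedding $\iota:k\to\bar{\mathbb Q}_p$, it defines a filtered vector bundle with connection $D(L)$, see section 3.a. We call the jumps of the filtration, counted with multiplicity, the *Hodge weights* of $L$ at $\iota$. Thus $\mathbb Q_p(1)$ has Hodge weight $-1$.

By a *tower* we mean the extension $K_\infty/K$ defined by a closed subgroup $\pi_\infty\subset\pi$ which is normal in $\Pi$ and for which $\Gamma=\pi/\pi_\infty$ is a $p$-adic Lie group. Conjugation makes $\mathfrak g=\operatorname{Lie}\Gamma$ a local system. The tower is *of geometric type* if the constituents of $\mathfrak g$ are of geometric origin.

### 1.c. Local monodromy

Fix $\iota$ and a point $x\in U(\bar{\mathbb Q}_p)$, rational over a finite extension $k_v$ of $\mathbb Q_p$ containing $\iota(k)$. Take a closed disc around $x$ with coordinate $t$, and let $F$ be the completion of $k_v(t)$ for the Gauss norm of the disc. We obtain homomorphisms
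$$G_F=\mathrm{Gal}(\bar F/F)\longrightarrow\Pi,\qquad G_F^{\rm geo}=\mathrm{Gal}(\bar F/F\bar k_v)\longrightarrow\pi .$$
For a tower, let $\mathfrak h\subset\mathfrak g$ be the Lie algebra of the image of $G_F^{\rm geo}$. It is stable under $G_F$.

**Theorem 1.4.** *For a tower of geometric type, $\mathfrak g$ is de Rham at every $\iota$. For any $x$, if $k_v$ is large enough and the disc is small enough, all Hodge weights of $\mathfrak g/\mathfrak h$ are non-negative. Equivalently, over $F$ we have*
$$D(\mathfrak g)=D(\mathfrak h)+\mathrm{Fil}^0D(\mathfrak g).$$

The proof combines two familiar ideas. As in Sen's theorem [Se], the Higgs field belongs to the Lie algebra of the local Galois image. As in the work of Lawrence and Venkatesh [LV], the Zariski closure of a $p$-adic period map contains an orbit of the global monodromy group.

### 1.d. The Mordell–Weil module

For an abelian scheme $A$ over $U$ and a tower $K_\infty/K$, put
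$$X=\operatorname{Hom}(A(K_\infty),\mathbb Z_p)\otimes_{\mathbb Z_p}\mathbb Q_p,\qquad \Lambda=\mathbb Z_p[[\Gamma]]\otimes_{\mathbb Z_p}\mathbb Q_p .$$
Then $X$ is a module over the noetherian ring $\Lambda$, with a compatible action of $\Pi$. Our main result restricts its finite dimensional quotients.

**Theorem 1.5.** *Let $A$ be degenerating and let the tower be of geometric type. Let $Q$ be a finite dimensional quotient of the $\Lambda$-module $X$ by a $\Pi$-stable submodule, and assume that the constituents of $Q$ are of geometric origin. Then at every $\iota$ the local system $Q$ is de Rham and all its Hodge weights are zero.*

To prove this we enlarge the tower by the Kummer extension attached to $Q$. On a disc where $A$ degenerates, uniformization gives an upper bound for the local monodromy of the enlarged tower. Comparing it with the lower bound of theorem 1.4 shows that $Q$ has no negative Hodge weights. Frobenius weights then exclude the positive ones.

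## 2. Applications to Mordell–Weil ranks

We first deduce theorems 1.2 and 1.3 from theorem 1.5. We also use lemmas 3.2 and 4.1, whose proofs do not depend on this section.

### 2.a. Specialization and control

Let $T$ be the $p$-adic Tate module of $A$ and $V=T\otimes\mathbb Q_p$. The variety $A$ is degenerating if and only if $V$ has no non-zero subspace, stable under an open subgroup of $\pi$, on which all inertia groups in that subgroup act through finite quotients. Indeed, over $\mathbb C$ the largest such subspace is a sum of isotypic components for the connected monodromy group and is defined over $\mathbb Q$. So it comes from an abelian subvariety [De1, §4.4], and the criterion of Néron–Ogg–Shafarevich applies. A degenerating variety has no isotrivial factor, so its points over any finite extension of $K$ form a finitely generated group by the Lang–Néron theorem.

**Lemma 2.1.** *Let $A\to U$ be a degenerating abelian scheme and $Y\to U$ a smooth projective morphism, where $U$ is a smooth complex curve. There are data $(U_0,A_0,Y_0)$ of the same kind over $\bar{\mathbb Q}$ and an isomorphism $\pi_1(U)\simeq\pi_1(U_0)$, compatible with the cohomology of the two families, such that over corresponding finite covers the rank of $A$ is at most that of $A_0$.*

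*Proof.* Spread the data out over a smooth $\bar{\mathbb Q}$-variety, and choose a Zariski dense formal arc through one of its $\bar{\mathbb Q}$-points. This identifies $\mathbb C$ with an algebraic closure of $\bar{\mathbb Q}((s))$ so that the data extend over $\bar{\mathbb Q}[[s]]$, with $U$ the complement of an étale divisor in a smooth projective curve. Take the special fibre. Specialization gives an isomorphism of fundamental groups that respects inertia groups and local systems [SGA1, exp. XIII], so $A_0$ is degenerating.

After extracting a root of $s$, a given finite cover extends to the model. A given section over it then extends by Weil's extension theorem. The section and its specialization have the same Kummer class with coefficients in $T$. Since the Mordell–Weil group is finitely generated, this class is torsion only if the section is. So specialization is injective modulo torsion. ∎

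Now work over a number field. For an open subgroup $\Delta\subset\Gamma$, let $K_\Delta$ be its fixed field and $I_\Delta$ the augmentation ideal of $\mathbb Z_p[[\Delta]]\otimes\mathbb Q_p$.

**Lemma 2.2.** *The $\Lambda$-module $X$ is finitely generated. If $A$ is degenerating, there is a constant $c$ with $\operatorname{rk}A(K_\Delta)\le\dim X/I_\Delta X+c$ for all $\Delta$.*

*Proof.* The group $\operatorname{Hom}(A(K_\infty),\mathbb Z_p)$ is Pontryagin dual to $A(K_\infty)\otimes\mathbb Q_p/\mathbb Z_p$. By Kummer theory and Shapiro's lemma the latter embeds in
$$H^1(\pi_\infty,A[p^\infty])=H^1\bigl(\pi,\mathcal C(\Gamma,A[p^\infty])\bigr),$$
where $\mathcal C$ denotes continuous maps. Since $\pi$ is topologically finitely generated, this is a subquotient of a finite power of $\mathcal C(\Gamma,A[p^\infty])$. This proves the first claim.

By inflation–restriction, the kernel of
$$A(K_\Delta)\otimes\mathbb Q_p/\mathbb Z_p\longrightarrow\bigl(A(K_\infty)\otimes\mathbb Q_p/\mathbb Z_p\bigr)^\Delta$$
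embeds in $H^1(\Delta,A(K_\infty)[p^\infty])$. The corank of this group is at most $2\dim A$ times the number of generators of $\Delta$, and that number is bounded independently of $\Delta$. The target has corank $\dim X/I_\Delta X$. ∎

### 2.b. Nilpotent towers

For nilpotent groups, first order information suffices to bound all coinvariants.

**Lemma 2.3.** *Let $\Gamma$ be a finitely generated nilpotent pro-$p$ group and $M$ a finitely generated $\Lambda$-module with $I_\Delta M=I_\Delta^2M$ for all open subgroups $\Delta$. Then $\dim M/I_\Delta M$ is bounded independently of $\Delta$.*

*Proof.* A central series of $\Delta$ with procyclic factors gives a centralizing sequence of generators of $I=I_\Delta$. Hence $I$ has the Artin–Rees property [MR, §4.2]: for each submodule $M'\subset M$ there is $b$ with $M'\cap I^bM\subset IM'$. As $IM=I^bM$ for all $b\geq1$, we obtain
$$M'\subset IM\quad\Longrightarrow\quad M'=IM'. \tag{$*$}$$
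Applying this to submodules of the form $IM'$ shows that the hypothesis passes to submodules. It clearly passes to quotients.

We use induction on $\dim\Gamma$, the case of a finite group being trivial. If $\Gamma$ is infinite, it has a central element $z$ of infinite order. Put
$$M_0=\bigcup_n\ker\,(z^{p^n}-1)^n,\qquad M_1=M/M_0 .$$
Each $z^{p^n}-1$ is injective on $M_1$. Given $\Delta$, choose $n$ with $z^{p^n}\in\Delta$. Then $(z^{p^n}-1)M_1$ is isomorphic to $M_1$ and contained in $I_\Delta M_1$, so $(*)$ for $M_1$ gives $M_1=I_\Delta M_1$. Thus $M/I_\Delta M$ is a quotient of $M_0/I_\Delta M_0$.

By noetherianity, $M_0$ is killed by $(z^{p^m}-1)^m$ for some $m$. It therefore has a finite filtration whose graded pieces are modules over the quotient of $\Gamma$ by the closed subgroup generated by $z^{p^m}$. They satisfy the hypothesis of the lemma, so induction applies to them. ∎

*Proof of theorem 1.2.* After a finite extension of $K$, the Galois group is pro-$p$ and nilpotent, say of class $c$, and the algebraic monodromy group of $A$ is connected. Choose $U$ over which $A$ has good reduction and $K_\infty$ is unramified. We may enlarge $K_\infty$ to the maximal pro-$p$ extension of class at most $c$ that is unramified over $U$.

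We first bound the ranks of the finite levels. By lemma 2.1 we can assume that $A$ and $U$ are defined over a number field. The subgroup $\pi_\infty$ is characteristic in $\pi$, so we have a tower. It is of geometric type because $\pi$ acts unipotently on $\mathfrak g$.

Let $\Delta\subset\Gamma$ be open, and replace $U$ by the corresponding cover. Theorem 1.5 applies to $Q=X/I_\Delta^2X$, whose constituents are trivial. So the image of $\mathfrak g$ in $\operatorname{End}(Q)$ has all its Hodge weights equal to zero. By lemma 3.2(a) this image has Frobenius weights $\le-1$, so by lemma 3.2(b) it vanishes. Thus $\Delta$ acts on $Q$ through a finite group. It also acts unipotently, hence trivially. This means $I_\Delta X=I_\Delta^2X$, and lemmas 2.2 and 2.3 bound the ranks.

Next we bound the torsion, working again over $\mathbb C$. The algebraic monodromy group of $A$ is connected and semisimple [De1, cor. 4.2.9], and it has no invariants in $H=H_1(A_x(\mathbb C),\mathbb Q)$. The $(c+1)$-st term of the lower central series of the topological fundamental group has Zariski dense image in it. So finitely many elements of this term have no common fixed vector in $H\setminus\{0\}$, and hence fix only finitely many torsion points. They act trivially on $K_\infty$, so $A(K_\infty)$ has finite torsion, say of exponent $e$.

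Finally, some open normal subgroup $\Delta$ acts trivially on the finite dimensional space $A(K_\infty)\otimes\mathbb Q$. Then $e\cdot A(K_\infty)\subset A(K_\Delta)$, and finite generation follows. ∎

**Corollary 2.4.** *Let $U$ be a smooth geometrically connected curve over a finitely generated field $k$ of characteristic zero, and let $A$ be a degenerating abelian variety over $k(U)$. Let $\cdots\to U_2\to U_1\to U$ be geometrically connected étale covers over $k$ that become Galois over $\bar k$, and whose groups have a solvable $p$-adic Lie group as their limit. Then $\bigcup_nA(\bar k(U_n))$ is finitely generated.*

*Proof.* The Lie algebra $\mathfrak g$ is a representation of $\pi_1(U)$. By Lie's theorem, after passing to a finite cover, the constituents of $\mathfrak g\otimes\bar{\mathbb Q}_p$ are characters. Each is fixed by an open subgroup of $\mathrm{Gal}(\bar k/k)$. The first homology of a smooth curve has negative Frobenius weights, so these characters have finite order. Hence $\mathfrak g$ is nilpotent. Now embed $\bar k$ in $\mathbb C$ and apply theorem 1.2. ∎

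### 2.c. Towers cut out by local systems

**Theorem 2.5.** *Let $A$ be a degenerating abelian scheme over a curve $U$ over a number field. Let $L$ be a $\Pi$-stable lattice in a local system with constituents of geometric origin, and let $K_n/K$ be cut out by $L/p^nL$. Assume that the Lie algebra $\mathfrak g$ of the resulting tower has a non-zero Hodge weight at some $\iota$. Then $X$ is torsion over the Iwasawa algebra of any open uniform subgroup, and*
$$\operatorname{rk}A(K_n)=O\bigl([K_n:K]^{1-1/d}\bigr),\qquad d=\dim\mathfrak g .$$

*Proof.* Replacing $K$ by some $K_n$, we may assume that $\Gamma$ is uniform, so that $\Lambda$ is a domain. Let $J_m\subset\Lambda$ be the annihilator of $\bigoplus_{j\le m}L^{\otimes j}\otimes\mathbb Q_p$. This is a $\Pi$-stable two-sided ideal of finite codimension. Polynomials in the matrix entries are dense in the continuous functions on $\Gamma$, so $\bigcap_mJ_m=0$.

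As a representation of $\Gamma$, the quotient $Q_m=X/J_mX$ is a subquotient of a sum of tensor powers of $L\otimes\mathbb Q_p$. By theorem 1.5 all its Hodge weights are zero. The kernels of the maps $\mathfrak g\to\operatorname{End}(Q_m)$ decrease with $m$, and they are non-zero by our hypothesis on $\mathfrak g$. So they have a common element $\nu\ne0$. After scaling $\nu$, the element $\gamma=\exp(\nu)\neq1$ lies in $\Gamma$ and acts trivially on every $Q_m$.

For any $\Lambda$-linear map $\varphi:X\to\Lambda$ we get
$$(\gamma-1)\varphi(X)\subset\bigcap_mJ_m=0,$$
hence $\varphi=0$. Therefore $X$ is torsion.

For a finitely generated torsion module, Harris's theorem [Ha; BLLS, th. 2.1] bounds the dimension of the coinvariants under $\Gamma^{p^n}$ by $O(p^{(d-1)n})$. The subgroups $\Gamma^{p^n}$ and $\mathrm{Gal}(K_\infty/K_n)$ agree up to bounded index, and $[\Gamma:\Gamma^{p^n}]=p^{dn}$. Now apply lemma 2.2. ∎

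By lemma 3.2, the hypothesis on $\mathfrak g$ holds whenever $\mathfrak g$ is not semisimple. This covers, for instance, infinite towers obtained by adjoining all $p$-power division points of non-torsion sections of a non-isotrivial elliptic curve.

*Proof of theorem 1.3.* By lemma 2.1 we may work over a number field, with $Y$ smooth and projective over $U$. Suppose that all Hodge weights of $\mathfrak g$ at some $\iota$ are zero. Then the same holds for $\mathfrak h\subset\mathfrak g$, so the Higgs field of the Gauss–Manin connection vanishes by lemma 4.1(b). The Hodge filtration is therefore horizontal. Over $\mathbb C$ the monodromy then preserves a lattice and the positive definite Hodge form, so it is finite. This contradicts $d>0$. Hence theorem 2.5 applies. ∎

## 3. Towers of geometric type

In this section we realize a tower inside a de Rham local system and compare its monodromy group with the differential Galois group of the associated connection.

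### 3.a. A reminder on de Rham local systems

We use the following results. In (R1)–(R3) the base field is $k_v$.

**(R1)** [LZ, th. 3.9; DLLZ, th. 1.1 and §4.1] A local system on $U_{k_v}$ is de Rham as soon as its stalk at one closed point is. De Rham local systems are stable under subquotients, duals and tensor products. On them there is a rank preserving tensor functor $D$ to algebraic vector bundles with a regular connection and a Griffiths transversal filtration, and both $D$ and $\operatorname{gr}D$ are exact. We have
$$\dim L^\pi=\dim H^0_{\rm dR}(U_{k_v},D(L)).$$
For smooth projective $f$, the functor sends $R^if_*\mathbb Q_p$ to the Gauss–Manin connection with its Hodge filtration.

**(R2)** [Pe] Let the absolute Galois group of $k_v$ act on $\pi$ via a rational base point. Then every finite dimensional subrepresentation of the ring of functions on the pro-algebraic completion of $\pi$ is de Rham.

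**(R3)** [Br] For de Rham representations of $G_F$ there is a functor, again denoted by $D$, to filtered $F$-vector spaces with connection. It has the same exactness, tensor and transversality properties. By functoriality of the period rings, it is compatible with restriction from $U_{k_v}$.

If a de Rham representation of $G_F$ factors over the Galois group of $k_v$, then it is de Rham in Fontaine's sense. To see this, restrict it to the completion of $F(t^{1/p^\infty})$, a complete discretely valued extension of $k_v$ with perfect residue field [Mo]. For such a representation $D$ is a base change from $k_v$, so its filtration is horizontal.

**(R4)** [De1, §4.2] For smooth projective $f$, the representation of $\pi$ on $R^if_*\mathbb Q_p$ and the Gauss–Manin connection are semisimple. The identity component of the algebraic monodromy group is semisimple.

### 3.b. Linearization

**Lemma 3.1.** *Consider a tower of geometric type. After replacing $U$ by a finite cover in the tower, $\Gamma$ is an open subgroup of $G(\mathbb Q_p)$, where $G=S\ltimes N$ with $S$ connected semisimple and $N$ unipotent. There is a local system $L$, de Rham at every $\iota$, on which $\pi$ acts through a faithful algebraic representation of $G$. In particular $\mathfrak g\subset\operatorname{End}(L)$ is de Rham.*

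*Proof.* By (R4), the image of $\mathfrak g$ in the endomorphisms of its own semisimplification has a semisimple algebraic hull. A linear Lie algebra and its algebraic hull have the same derived algebra, so the image is itself semisimple. Hence the radical $\mathfrak n$ of $\mathfrak g$ acts nilpotently on $\mathfrak g$, and in particular is nilpotent.

By Levi's theorem, $\mathfrak g$ is then the Lie algebra of a simply connected group $G=S\ltimes N$ as in the statement. The algebraic group $\operatorname{Aut}(\mathfrak g)$ acts algebraically on $G$. Replace $\Gamma$ by the exponential of a small $\Pi$-stable lattice in $\mathfrak g$. It then embeds in $G(\mathbb Q_p)$, compatibly with conjugation. A rational point splits $\Pi$ as $\pi\rtimes\mathrm{Gal}(\bar k/k)$, and we get a continuous homomorphism
$$\Pi\longrightarrow\bigl(G\rtimes\operatorname{Aut}(\mathfrak g)\bigr)(\mathbb Q_p).$$
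The group on the right acts on $G$ by left translations and automorphisms. Let $L\subset\mathcal O(G)$ be a finite dimensional stable subspace that generates the algebra. Since $\Gamma$ is Zariski dense in $G$, the stalk of $L$ is a Galois stable space of functions on the pro-algebraic completion of $\pi$. So $L$ is de Rham by (R2) and (R1). ∎

### 3.c. Frobenius weights

Fix an isomorphism $\bar{\mathbb Q}_p\simeq\mathbb C$ and a rational point of $U$. We say that a local system has *Frobenius weights $\le w$* if, for almost all primes $\mathfrak l$ of $k$, the semisimplification of its stalk is unramified at $\mathfrak l$ and the eigenvalues of geometric Frobenius have absolute value at most $(\mathrm N\mathfrak l)^{w/2}$.

**Lemma 3.2.** *(a) For a tower of geometric type, the radical $\mathfrak n$ of $\mathfrak g$ has Frobenius weights $\le-1$.*

*(b) Let $M$ be de Rham at every $\iota$, with Frobenius weights $\le w$, and let $h_\iota(M)$ be the sum of its Hodge weights at $\iota$. Then*
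$$\sum_\iota h_\iota(M)\le\frac w2\,[k:\mathbb Q]\dim M .$$

*Proof.* (a) We may assume that we are in the situation of lemma 3.1. The Lie algebra $\mathfrak n$ is generated by $\mathfrak a=\mathfrak n/[\mathfrak n,\mathfrak n]$, so it suffices to treat $\mathfrak a$. This is a representation of $S$, hence semisimple under $\pi$.

Let $W=R^if_*\mathbb Q_p$ with $f$ smooth and projective. Let $W'\subset W$ be the sum of the simple $\pi$-submodules that occur in $\mathfrak a$. It is a representation of $S$ and a direct summand of $W$ under $\pi$. Since $\Gamma$ is Zariski dense in $G$, we have a Galois equivariant injection
$$\operatorname{Hom}_\pi(\mathfrak a,W)=\operatorname{Hom}_S(\mathfrak a,W')=H^1(G,W')\hookrightarrow H^1(U_{\bar k},W).$$
The target has Frobenius weights $\ge i+1$ by [De2, cor. 3.3.5], while $W$ is pure of weight $i$. Hence $\operatorname{Hom}_\pi(\mathfrak a,W)^\vee\otimes W$ has Frobenius weights $\le-1$. By evaluation, $\mathfrak a$ embeds in a finite sum of such local systems.

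(b) The determinant of the stalk is a de Rham character, hence locally algebraic [Ser, chap. III]. Its composite with the transfer from $\mathrm{Gal}(\bar{\mathbb Q}/\mathbb Q)^{\rm ab}$ is therefore $\mathbb Q_p(-h)$ up to a character of finite order, where $h=\sum_\iota h_\iota(M)$. Evaluate at a large prime $\ell$ that splits completely in $k$. This gives $\ell^h\le\ell^{\,w[k:\mathbb Q]\dim M/2}$. ∎

### 3.d. The differential Galois group

Take $L$ and $G$ as in lemma 3.1, and fix $\iota$ and $x\in U(k_v)$. Let $\mathcal A$ be the Zariski closure of $\pi_1(U_{k_v})$ in $\mathrm{GL}(L)$. It contains $G$ as a normal subgroup. The fibre of $D$ at $x$ is a fibre functor on $\operatorname{Rep}(\mathcal A)$. Over $\bar{\mathbb Q}_p$ we identify it with the forgetful functor. The differential Galois group $G_\nabla$ of $D(L)$ over $\bar{\mathbb Q}_p(U)$ then becomes a subgroup of $\mathcal A_{\bar{\mathbb Q}_p}$.

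**Proposition 3.3.** *We have $G_\nabla=G_{\bar{\mathbb Q}_p}$. Hence $\operatorname{Lie}G_\nabla$ is the fibre of $D(\mathfrak g)$ at $x$, extended to $\bar{\mathbb Q}_p$.*

*Proof.* We omit the extension of scalars from the notation. For a representation $M$ of $\mathcal A$, the local system $M^G$ is geometrically constant, so its connection is trivial. Thus $M^G\subset M^{G_\nabla}$, and (R1) shows that both spaces have the same dimension. It follows that
$$G_\nabla\subset G,\qquad\mathcal O(\mathcal A)^{G_\nabla}=\mathcal O(\mathcal A)^G .$$
It remains to see that $\mathcal A/G_\nabla$ is affine, for then it equals $\mathcal A/G$.

Let $M$ be a graded piece of the socle filtration of $\mathfrak g$ under $\pi$. It is a quotient of a sum of local systems $\operatorname{Hom}_\pi(W,M)\otimes W$ with $W=R^if_*\mathbb Q_p$. Each first factor is geometrically constant and de Rham. So $D(M)$ is a quotient of a sum of Gauss–Manin connections, and it is semisimple by (R4).

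The unipotent radical $R_u(G_\nabla)$ therefore acts trivially on all these graded pieces. The kernel of the action of $G$ on them has identity component $N$. Hence $R_u(G_\nabla)\subset N\subset R_u(\mathcal A)$, and $G_\nabla R_u(\mathcal A)/R_u(\mathcal A)$ is reductive. By Matsushima's criterion, $\mathcal A/G_\nabla R_u(\mathcal A)$ is affine. The variety $\mathcal A/G_\nabla$ is an étale locally trivial fibration over it whose fibres are affine spaces, so it is affine too. ∎

## 4. Local monodromy

We now prove theorem 1.4. Write $\partial=d/dt$. The constants of $\partial$ in $F$ are $k_v$, and those in $F'=F\bar k_v$ are $\bar k_v=\bar{\mathbb Q}_p$.

### 4.a. The Higgs field

Let $L$ be a de Rham representation of $G_F$. Denote by $\mathfrak h\subset\operatorname{End}(L)$ the Lie algebra of the image of $G_F^{\rm geo}$, by $H$ the Zariski closure of this image, and put $\bar{\mathfrak h}=\operatorname{Lie}H$. By transversality, $\nabla_\partial$ induces an $F$-linear endomorphism $\theta$ of degree $-1$ of $\operatorname{gr}D(L)$, the *Higgs field*.

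**Lemma 4.1.** *(a) All Hodge weights of $\bar{\mathfrak h}/\mathfrak h$ are zero.*

*(b) We have $\theta\in\operatorname{gr}^{-1}D(\mathfrak h)$.*

*Proof.* (a) We have $[\bar{\mathfrak h},\bar{\mathfrak h}]=[\mathfrak h,\mathfrak h]$. The group $H^\circ/[H^\circ,H^\circ]$ is the product of a torus and a vector group. By Zariski density, $\mathfrak h$ surjects onto the Lie algebra of the vector group. So $\bar{\mathfrak h}/\mathfrak h$ is a quotient of the Lie algebra of the torus. The compact group $G_F$ acts on the torus by algebraic automorphisms. These form a countable group, so the action factors over a finite quotient.

(b) Let $\mathcal B$ be the Zariski closure of $G_F$ in $\mathrm{GL}(L)$. It contains $H$ as a normal subgroup. By (R3), $\omega=\operatorname{gr}D$ is a fibre functor on $\operatorname{Rep}(\mathcal B)$. The Higgs field is defined for every object of this category, is functorial, and satisfies the Leibniz rule for tensor products. So it is an element of
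$$\operatorname{Lie}\operatorname{Aut}^\otimes(\omega)=\omega(\operatorname{Lie}\mathcal B).$$
Representations of $\mathcal B/H$ factor over the Galois group of $k_v$, so their Higgs field vanishes by (R3). Thus $\theta$ maps to zero in $\omega(\operatorname{Lie}(\mathcal B/H))$, which means $\theta\in\omega(\bar{\mathfrak h})$. It has degree $-1$, so the claim follows from (a). ∎

### 4.b. Orbits in the flag variety

Now suppose that $L$ comes from a de Rham local system on $U_{k_v}$. Choose the disc so small that its connection has a basis of horizontal sections on the disc. Let $B$ be the $k_v$-vector space of these sections. We identify it with the fibre at $x$, and over $F$ we have $D(L)=B\otimes F$.

**Proposition 4.2.** *After extension of scalars to $F'$, we have*
$$\operatorname{Lie}G_\nabla\ \subset\ D(\bar{\mathfrak h})+\mathrm{Fil}^0\operatorname{End}D(L).$$

*Proof.* The subspace $D(\bar{\mathfrak h})\subset\operatorname{End}(B)\otimes F$ is horizontal, so it equals $\mathfrak b\otimes F$ for a Lie subalgebra $\mathfrak b\subset\operatorname{End}(B)$. Any two fibre functors on $\operatorname{Rep}(\mathcal B)$ become isomorphic over $\bar F$, so there $\mathfrak b$ is conjugate to $\bar{\mathfrak h}$. Hence $\mathfrak b$ is the Lie algebra of a connected algebraic subgroup $H'\subset\mathrm{GL}(B)$.

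The Hodge filtration is an $F'$-valued point $y$ of a flag variety of $B$. The tangent space at $y$ is $\operatorname{End}D(L)/\mathrm{Fil}^0$, extended to $F'$. By lemma 4.1 there is $\xi\in\mathfrak b\otimes F$ such that $\nabla_\partial-\xi$ preserves the filtration. In other words, the derivative of $y$ is
$$\partial y=\xi\cdot y .$$

Let $Z$ be the Zariski closure of $y$ over $\bar{\mathbb Q}_p$, and let $Z'$ be the closure of $H'\cdot Z$. Both are irreducible, and no proper closed $H'$-stable subset of $Z'$ contains $y$. An $H'$-invariant rational function $\phi$ on $Z'$ is therefore regular at $y$, and
$$\partial(\phi(y))=d\phi(\xi\cdot y)=0 .$$
So $\phi(y)\in\bar{\mathbb Q}_p$. Then $\phi$ is constant on $Z$, and by invariance it is constant on $Z'$. By Rosenlicht's theorem $Z'$ has a dense $H'$-orbit. This orbit contains $y$, so
$$T_yZ\subset\mathfrak b\cdot y .$$

On the other hand, the coordinates of the horizontal sections generate inside $F'$ a Picard–Vessiot extension of $\bar{\mathbb Q}_p(U)$. The Hodge filtration is algebraic, so $y$ is defined over this extension, and the Galois group acts on $y$ through the linear action of $G_\nabla$ on the flag variety. Field automorphisms that fix the constants do not change the Zariski closure of $y$. So $Z$ is stable under $G_\nabla$, and $\operatorname{Lie}G_\nabla\cdot y\subset T_yZ$. The two inclusions give the claim. ∎

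*Proof of theorem 1.4.* After enlarging $k_v$, a finite étale cover splits completely over a small disc around $x$. So we may pass to such a cover and take $L$ as in lemma 3.1. Then $\mathfrak g$ is de Rham, and $\mathfrak h\subset\bar{\mathfrak h}\subset\mathfrak g$. Propositions 3.3 and 4.2 give
$$D(\mathfrak g)\subset D(\bar{\mathfrak h})+\mathrm{Fil}^0\operatorname{End}D(L).$$
Since $\operatorname{gr}D$ is exact, $D(\mathfrak g)\cap\mathrm{Fil}^0\operatorname{End}D(L)=\mathrm{Fil}^0D(\mathfrak g)$. Thus $\mathfrak g/\bar{\mathfrak h}$ has non-negative Hodge weights. By lemma 4.1(a) the same holds for $\mathfrak g/\mathfrak h$. ∎

## 5. Kummer theory

It remains to prove theorem 1.5. We may replace $U$ by a finite étale Galois cover and $K_\infty$ by the compositum. Indeed, the trace map shows that the new module $X$ surjects onto the old one. An isogeny decomposition of $A$ decomposes $X$ as a direct sum, and $Q$ is the sum of the images of the summands.

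So we may assume that $A$ is geometrically simple and principally polarized, that $A[12]$ is constant, that all geometric endomorphisms are defined over $U$, and that the algebraic monodromy group is connected.

### 5.a. Discs on which the abelian variety degenerates

Let $\sigma$ be a Galois automorphism that fixes $A[p^\infty]$ and a point $P$. For a compatible system of points $P_n$ with $p^nP_n=P$, put
$$\langle\sigma,P\rangle=(\sigma P_n-P_n)_n\in T .$$
This is independent of the chosen system. For an elliptic curve, the next lemma is the usual description of Kummer classes on a Tate curve, compare [CG].

**Lemma 5.1.** *For every $\iota$ there is a point $x\in U(\bar{\mathbb Q}_p)$ such that, for all small discs around $x$, there is a subspace $\Phi\subset V^\vee$ with the following properties.*

*(a) The group $G_F$ acts trivially on $\Phi$.*

*(b) If $\sigma\in G_F$ fixes $A[p^\infty]$ and $P\in A(\bar F)$, then $\Phi$ annihilates $\langle\sigma,P\rangle$.*

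*(c) The subspace $\Phi$ generates $V^\vee$ as a module over the Lie algebra of the image of $\pi$.*

*Proof.* Let $s$ be a place where $A$ does not have potentially good reduction. The moduli map sends $s$ to the boundary of the minimal compactification of the moduli space of principally polarized abelian varieties, which is a projective scheme over $\mathbb Z$ [FC, th. V.2.3]. All points of a small $p$-adic disc around $s$ have the same reduction as $s$ in this scheme. Take $x\ne s$ in such a disc. Then $A_F$ does not have potentially good reduction.

Since $A[12]$ is constant, $A_F$ has semistable reduction with split toric part. Raynaud's uniformization [FC, chap. II, III] gives
$$A(\bar F)=\tilde A(\bar F)/Y,$$
where $\tilde A$ is semiabelian and $Y\simeq\mathbb Z^r$ is a constant lattice with $r>0$. There is a Galois invariant valuation homomorphism $\tilde A(\bar F)\to\mathbb R^r$ that is injective on $Y$. We have a surjection $V\to Y\otimes\mathbb Q_p$ whose kernel is the rational Tate module of $\tilde A$. Put $\Phi=(Y\otimes\mathbb Q_p)^\vee$. Then (a) holds.

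For (b), lift $P$ to $u\in\tilde A(\bar F)$. The element $\sigma u-u$ lies in $Y$ and has valuation zero, so it vanishes. Computing $\langle\sigma,P\rangle$ with division points of $u$ shows that it lies in the Tate module of $\tilde A$.

For (c), we first check that $\operatorname{End}_\pi(V)=\operatorname{End}(A)\otimes\mathbb Q_p$. Since $A$ is simple, its rational homology is an isotypic local system. Its complexification is therefore a sum $\bigoplus_jW_j\otimes M_j$, where the $W_j$ are irreducible and conjugate under $\operatorname{Aut}(\mathbb C)$. Each $W_j$ underlies a polarized complex variation of Hodge structure, and the multiplicity spaces $M_j$ are constant Hodge structures [De3, prop. 1.13].

The monodromy of each $W_j$ around $s$ is quasi-unipotent of infinite order. So $W_j$ is not unitary, and it has at least two Hodge types. The homology of $A$ has only two Hodge types, so each $M_j$ has just one. Hence all endomorphisms of the local system are of type $(0,0)$, and they come from $A$ [De1, §4.4].

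Now $Y\otimes\mathbb Q$ is a non-zero vector space over the division algebra $\operatorname{End}(A)\otimes\mathbb Q$. So $\Phi$ is stable under $\operatorname{End}_\pi(V)$, which acts faithfully on it. The monodromy group is connected and semisimple, so its Lie algebra has the same commutant and the same submodules as $\pi$. The submodule generated by $\Phi$ is thus a sum of isotypic components of $V^\vee$. By faithfulness it contains all of them. ∎

### 5.b. The Kummer tower

The following construction is modelled on the Kummer theory of Bashmakov and Ribet [Ri]. Let $\pi'\subset\pi_\infty$ be the kernel of the action on $T$. The pairing above and the quotient map $X\to Q$ give a continuous $\Pi$-equivariant homomorphism
$$\kappa:\ \pi'\longrightarrow\operatorname{Hom}(A(K_\infty),T)\longrightarrow Q\otimes V .$$
Let $R\subset Q\otimes V$ be the $\mathbb Q_p$-span of its image.

The group $\pi/\ker\kappa$ is an extension of the $p$-adic Lie group $\pi/\pi'$ by a lattice in $R$. So it is a $p$-adic Lie group and defines a tower. Its Lie algebra $\tilde{\mathfrak g}$ contains $R$ as an abelian ideal, and $\tilde{\mathfrak g}/R\subset\mathfrak g\oplus\operatorname{End}(V)$. The tower is therefore of geometric type. The Lie algebra $\tilde{\mathfrak g}$ acts on $Q$ and on $V$, and the induced action on $R$ is the adjoint one.

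**Lemma 5.2.** *The contraction $R\otimes V^\vee\to Q$ is surjective. The local system $Q$ is de Rham at every $\iota$ and has Frobenius weights $\le0$.*

*Proof.* Put $\Delta=\pi_\infty/\pi'$. By inflation–restriction, the kernel of the Kummer map
$$A(K_\infty)\otimes\mathbb Q_p/\mathbb Z_p\longrightarrow\operatorname{Hom}(\pi',A[p^\infty])$$
embeds in $H^1(\Delta,A[p^\infty])$. The group $\Delta$ is a closed normal subgroup of the image of $\pi$ in $\mathrm{GL}(T)$, so its Lie algebra is semisimple or zero. By Lazard's comparison theorem and Whitehead's lemma, $H^1(\Delta,V)=0$. Hence $H^1(\Delta,A[p^\infty])$ is finite. Pontryagin duality now gives the surjectivity.

The abelian ideal $R$ lies in the radical of $\tilde{\mathfrak g}$. By lemmas 3.1 and 3.2(a) it is de Rham, with Frobenius weights $\le-1$. Since $V^\vee$ is de Rham and pure of weight one, the remaining claims follow. ∎

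### 5.c. Comparison of the two bounds

*Proof of theorem 1.5.* Fix $\iota$, and choose $x$ as in lemma 5.1. Take $k_v$ and the disc so that theorem 1.4 holds for the Kummer tower. Let $\tilde{\mathfrak h}\subset\tilde{\mathfrak g}$ be the Lie algebra of its local monodromy. In what follows, $D$ is the functor over $F$.

By lemma 5.1(b), the contraction $\Phi\otimes R\to Q$ vanishes on $\Phi\otimes(R\cap\tilde{\mathfrak h})$. The quotient $R/(R\cap\tilde{\mathfrak h})$ embeds in $\tilde{\mathfrak g}/\tilde{\mathfrak h}$, so its Hodge weights are non-negative. As $G_F$ acts trivially on $\Phi$, the image of the contraction has non-negative Hodge weights as well. Hence the subspace
$$\mathcal N=\{\mu\in D(V^\vee)\ \mid\ \mu(D(R))\subset\mathrm{Fil}^0D(Q)\}$$
contains $D(\Phi)$.

We claim that $\mathcal N$ is stable under the Lie subalgebra $\mathfrak p=\mathrm{Fil}^0D(\tilde{\mathfrak g})$. For $\xi\in\mathfrak p$, $\mu\in\mathcal N$ and $r\in D(R)$, we have
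$$(\xi\mu)(r)=\xi\bigl(\mu(r)\bigr)-\mu(\xi r).$$
The first term lies in $\mathrm{Fil}^0D(Q)$ because $\xi$ preserves the filtration. The second lies there because $\xi r\in D(R)$. This proves the claim.

Theorem 1.4 says that $D(\tilde{\mathfrak g})=\mathfrak p+D(\tilde{\mathfrak h})$. By the Poincaré–Birkhoff–Witt theorem, the enveloping algebras therefore satisfy
$$\mathcal U(D(\tilde{\mathfrak g}))=\mathcal U(\mathfrak p)\cdot\mathcal U(D(\tilde{\mathfrak h})).$$
The Lie algebra $D(\tilde{\mathfrak h})$ annihilates $D(\Phi)$ by lemma 5.1(a). Lemma 5.1(c) and the exactness of $D$ now give
$$D(V^\vee)=\mathcal U(D(\tilde{\mathfrak g}))\cdot D(\Phi)=\mathcal U(\mathfrak p)\cdot D(\Phi)\subset\mathcal N .$$
By the surjectivity in lemma 5.2, it follows that $D(Q)=\mathrm{Fil}^0D(Q)$.

Thus the Hodge weights of $Q$ are non-negative at every $\iota$. By lemmas 5.2 and 3.2(b), their sum over all $\iota$ is at most zero. So they all vanish. ∎
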